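\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[headings]{fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\hd}{\dim_{\HH}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fh}{\mathfrak h}
\title{Generic regularity for the classical obstacle problem up to dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study continuous monotone families $u^t$ of solutions to the classical obstacle problem in a ball of $\R^n$, with uniformly increasing boundary values.
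For $n\le6$ we show that almost every $u^t$ has no interior singular point.
For $n\ge6$ we show that the singular set of almost every $u^t$ has zero $\HH^{n-6}$ measure.
The proof compares the solutions at two neighboring singular points with each other, which gains one order in the estimate for the parameter.
It also uses a two-sheeted expansion at odd frequencies and a tangential smoothing estimate at anomalous points.

\medskip\noindent\textbf{Keywords.} Obstacle problem; Schaeffer's conjecture; singular set; monotone families; Jacobi fields.
\end{abstract}

\section{Introduction and reduction to the singular strata}\label{sec:intro}

\subsection{The problem and the main theorem}
Let $n\ge2$ and $I=(-1,1)$. We study families of solutions of
\begin{equation}\label{eq:obstacle}
 \Delta u^t=\one_{\{u^t>0\}},\qquad u^t\ge0\qquad\text{in }B_1\subset\R^n,\quad t\in I,
\end{equation}
in the setting of \cite{FRS} and \cite{Kim}.
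Thus $u^t(x)$ is continuous on $\overline{B_1}\times I$ and nondecreasing in $t$, and for every $t$ and every compact $\mathcal K\subset\partial B_1\cap\{u^t>0\}$ there is $c>0$ with
\begin{equation}\label{eq:increase}
 u^{t'}-u^t\ge c\,(t'-t)\quad\text{on }\mathcal K,\qquad t<t'<1 .
\end{equation}
The basic example is given by boundary data $g+t\ge0$.
A free boundary point $x\in B_1$ is singular if $r^{-2}u^t(x+r\,\cdot)$ converges to a quadratic form as $r\to0$.
We write $\Sigma^t$ for the set of these points.

\begin{theorem}\label{thm:main}
Let $\{u^t\}_{t\in I}$ be a family as above.
\begin{enumerate}
\item[(a)] If $n\le6$, then $\Sigma^t=\emptyset$ for almost every $t$.
\item[(b)] If $n\ge6$, then $\HH^{n-6}(\Sigma^t)=0$ for almost every $t$.
\item[(c)] If $n\le5$ and $t\mapsto\int_{B_1}u^t$ is locally Lipschitz, as it is for data $g+t$, then
$\hd\{t:\Sigma^t\ne\emptyset\}\le(n-2)/4$.
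\end{enumerate}
\end{theorem}

Schaeffer \cite{Schaeffer} conjectured that generic solutions have no singular points, and Monneau \cite{Monneau} proved this in the plane.
Figalli, Ros-Oton, and Serra \cite{FRS} obtained $\HH^{n-4}(\Sigma^t)=0$ for almost every $t$, which settles $n\le4$.
The closest earlier work is that of Kim \cite{Kim}, which states (a) for $n=5$; see also Remark~\ref{rem:kim}.
Theorem~\ref{thm:main} adds dimension six and lowers the exponent of \cite{FRS} by two in all higher dimensions.
It leaves the conjecture open for $n\ge7$.

As in \cite{FRS}, we bound the difference of parameters of two singular points by a power of their distance $d$.
In \cite{FRS} this power comes from comparing a solution with its expansion at one point.
We compare the two solutions with each other, after aligning them by a similarity.
Their difference is $O(d)$ at unit scale, and this factor survives at all smaller scales.
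The resulting estimate, Proposition~\ref{prop:main}, needs neither uniqueness nor a classification of blow-ups.

Several ideas have precedents.
Jacobi fields along the spine of a cone go back to Simon \cite{Simon}; Chodosh, Mantoulidis, Schulze, and Wang \cite{CMSW} use them to improve such parameter estimates for minimizing hypersurfaces.
For the Signorini problem, power rates at odd frequencies are due to Savin and Yu \cite{SY} and to Carducci and Velichkov \cite{CV}, and rates at half-integer frequencies to Franceschini and Serra \cite{FrSe}.
Kim \cite{Kim} transfers such rates to \eqref{eq:obstacle} in $\R^5$.
At rank-one cubic points he improves the remainder through its trace and obtains the modulus $d^3|\log d|$.
Section~\ref{sec:odd} develops that scheme with curved sheets, and gives a direct proof of the rates.

Section~\ref{sec:compare} contains the comparison estimate.
The lower strata are treated in Section~\ref{sec:lower}, frequency three and frequencies at least five in Section~\ref{sec:odd}, and frequencies in $(3,4]$ in Section~\ref{sec:middle}.
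Section~\ref{sec:end} assembles the cases.

\subsection{Tangent spaces and the parameter projection}
Let $\Sigma=\{(x,t):x\in\Sigma^t\}$, with projections $\pi_x,\pi_t$.
Franceschini and Zato\'n \cite[Theorem 1.2]{FZ} construct $\Sigma^\infty\subset\Sigma$ with
\begin{equation}\label{eq:FZ}
 \hd\pi_t(\Sigma^\infty)=0,\qquad \hd\pi_x(\Sigma\setminus\Sigma^\infty)\le n-2 .
\end{equation}
Let $I_0$ be the set of parameters at which the monotone function $t\mapsto\int_{B_1}u^t$ has finite upper right derivative.
It has full measure, and $I_0=I$ in part (c).
Put $\Sigma^*=\{(x,t)\in\Sigma\setminus\Sigma^\infty:t\in I_0\}$.

Call a subset of $\Sigma^*$ \emph{negligible} if almost all of its $t$-slices are $\HH^{n-6}$-null (when $n\ge6$), or if its parameter projection has dimension at most $(n-2)/4$ (when $n\le5$).
Countable unions of negligible sets are negligible.
We shall prove that $\Sigma^*$ is negligible.

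A \emph{piece} is a set $E\subset\Sigma^*$ with a separable metric $\varrho\ge|x-x'|+|t-t'|$.
We say that $\varrho$ \emph{controls} certain finite-dimensional data attached to the points if it also dominates the distance between those data.
This can always be arranged by adding terms to $\varrho$.
For $\xi=(x,t)\in E$, the notation $\xi'\searrow\xi$ means that $\xi'=(x',t')\in E\setminus\{\xi\}$, $t'\ge t$, and $\varrho(\xi',\xi)\to0$.
The piece has \emph{order} $\sigma$ at $\xi$ if $t'-t=O(|x'-x|^\sigma)$ as $\xi'\searrow\xi$.
The \emph{tangent space} $V_\xi$ is the linear span of all limits of $(x'-x)/|x'-x|$ as $\xi'\searrow\xi$.
It can only shrink if $E$ is made smaller or $\varrho$ larger.

\begin{lemma}\label{lem:projection}
The points $\xi$ of a piece $E$ that satisfy one of the following conditions form a negligible set:
\begin{enumerate}
\item[(i)] for some $j\in\{2,3,4\}$, $\dim V_\xi\le n-j$ and $E$ has order $6-j$ at $\xi$;
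\item[(ii)] $E$ has some order $\sigma>4$ at $\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (i) put $k=n-j$ and $\sigma=6-j$.
Choose a $k$-plane $\Pi$ from a fixed countable dense family so that $|x'-x|\le2|\pi_\Pi(x'-x)|$ as $\xi'\searrow\xi$.
In case (ii) take $\sigma$ rational.
Sort the points by $\Pi$, $\sigma$, the constants, and the size of the neighborhoods, and cut into sets of small $\varrho$-diameter.
On each of the countably many resulting sets the inequalities hold for every pair, since the point with the smaller parameter can serve as base.
So $t$ is a function $\tau$ on a set $F$, with $|\tau(a)-\tau(b)|\le C|a-b|^\sigma$.
Here $F\subset\R^k$ in case (i), and $\hd F\le n-2$ in case (ii), by \eqref{eq:FZ}.
For $n\le5$ the claim follows, because $(n-j)/(6-j)\le(n-2)/4$.

Let $n\ge6$.
If $F'\subset F$ is covered by balls of radii $r_i<\delta$ on which $\tau$ oscillates by at most $\eps r_i^\sigma$, then
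\[
 \int^*\HH^{n-6}_{2\delta}\bigl(F'\cap\tau^{-1}(t)\bigr)\,dt\le C\eps\sum_i r_i^{\,n-6+\sigma}.
\]
This settles (ii).
In case (i) we have $n-6+\sigma=k$, and we may assume $F$ compact.
The inequality disposes of the points of $F$ that are not density points.
For the others we argue as Bates \cite{Bates}.
Given $N$, a density point $a$ can be joined to each sufficiently close $b\in F$ by $N$ steps in $F$ of length at most $3|a-b|/N$.
Hence $|\tau(a)-\tau(b)|\le CN^{1-\sigma}|a-b|^\sigma$.
Apply the inequality to a Besicovitch cover and let $N\to\infty$.
\end{proof}

\subsection{Known results on blow-ups}
For $\xi=(x,t)\in\Sigma$ let $u_\xi=u^t(x+\cdot)$, and let $p_\xi$ be its quadratic blow-up.
When $\xi$ is fixed we translate it to $(0,0)$ and drop the subscript.
We then write
\[
 K=\{u=0\},\quad \Omega=\{u>0\},\quad L=\{p=0\},\quad m=\dim L,\quad x=(y,z)\in L\times L^\perp ,
\]
and fix a unit vector $\omega\in L^\perp$ and a small radius $r_0$.
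Also $\|f\|_r=\sup_{B_r}|f|$.
For a remainder $w$ we put $h(r)=\|w(r\,\cdot)\|_{L^2(\partial B_1)}$, and call the limits of $w(r_j\,\cdot)/h(r_j)$, $r_j\to0$, its blow-ups.

When $m=n-1$, a \emph{Signorini solution} is a continuous superharmonic function $q$ on $\R^n$ that is nonnegative on $L$ and harmonic outside $\{q=0\}\cap L$.
Homogeneous ones are harmonic polynomials if the degree is even, and are even in $z$ if the degree is not an integer.
In two variables $(s,z)$, the only nonzero ones with degree in $(3,4)$ are the positive multiples of
\[
 \psi=\operatorname{Re}(s+i|z|)^{7/2}
\]
and of its reflection in $s$; see \cite[Section 2.4]{FZ}.
No nonzero one has degree in an interval $(2k,2k+1)$, by Franceschini and Savin \cite[Theorem 1]{FrSa}.
We use four further facts.

\smallskip\noindent\textbf{(K1)} As $r\to0$, $r^{-2}\|u_\xi-p_\xi\|_r\to0$, locally uniformly in $\xi$ \cite{Caffarelli}.

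\smallskip\noindent\textbf{(K2)} Let $w=u-p\not\equiv0$.
By \cite[Section 2]{FiS} and \cite[Lemmas 3.6--3.7, Proposition 3.9]{FRS} there is $\lambda\ge2$ with
\begin{equation}\label{eq:growth}
 \|w\|_r\le Ch(r),\qquad c_\eps r^{\lambda+\eps}\le h(r)\le Cr^\lambda\qquad(\eps>0,\ r\le r_0).
\end{equation}
Blow-ups exist in the weak $H^1_{\rm loc}$ topology and are nonzero and $\lambda$-homogeneous.
If $m\le n-2$ they are harmonic polynomials.
The point is then \emph{anomalous} if $\lambda=2$, in which case each blow-up has the form
\begin{equation}\label{eq:anomalous}
 q=\nu|z|^2-y\cdot Ay,\qquad \nu>0,\quad\operatorname{tr}A=(n-m)\nu .
\end{equation}
Otherwise $u=p+O(|x|^3)$, and the point is \emph{ordinary}.
If $m=n-1$, then $\lambda>2$ and the blow-ups are Signorini solutions.
So $\lambda\ge3$ and $u=p+O(|x|^3)$.
Since $w$ is superharmonic and nonnegative on $L$, comparison in half-balls gives $w\ge-C|x|^2|z|$.
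Therefore
\begin{equation}\label{eq:slab}
 K\cap B_{r_0}\subset\{|z|\le C|x|^2\}\qquad\text{if }m=n-1 .
\end{equation}

\smallskip\noindent\textbf{(K3)} Suppose $m=n-1$ and $u=p+p_3+O(|x|^{3+\beta})$, where $\beta>0$ and $p_3$ is a harmonic cubic form odd in $z$.
Let $\mathcal P$ be the ansatz of \cite[Definition 4.5]{FRS}.
It is the sum of $p+p_3$ and a quartic form depending smoothly on $(p,p_3)$, and it satisfies $\Delta\mathcal P=1$ and $\mathcal P\ge-C|x|^5$.
Now let $w=u-\mathcal P$ and
\[
 \phi(r)=\frac{r^{2-n}\int_{B_r}|\nabla w|^2+\frac92r^9}{h(r)^2+r^9}.
\]
By \cite[Lemmas 4.7 and 4.9]{FRS}, $\phi(r)+Cr^{1/2}$ is nondecreasing and $r\|\nabla w\|_r\le C(\|w\|_{Cr}+r^5)$.
The constants depend only on $n$ and on bounds for $u$ and $p_3$.
Put $\lambda=\phi(0+)>3$.
If $\lambda\le4$, then \eqref{eq:growth} holds, and the blow-ups are locally uniform limits and nonzero $\lambda$-homogeneous Signorini solutions \cite[Lemma 4.1, Proposition 4.12]{FRS}.

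We also need this conclusion for $w_j(r_j\,\cdot)/h_j(r_j)$, where $r_j\to0$ and $w_j$ are the remainders of solutions $u_j\to u$ whose data $(p,p_3,\lambda)$ converge to those of $u$.
The proof is the same.
Indeed $\phi_j(r)\to\phi(r)$ for fixed $r$, so monotonicity forces $\phi_j(Rr_j)\to\lambda$ for every $R$.

\smallskip\noindent\textbf{(K4)} In the situation of (K3), suppose that $\lambda>4$, or that $\lambda=4$ and some blow-up vanishes on $L$.
Then
\[
 u=\mathcal P_4+O(|x|^5),\qquad \Delta\mathcal P_4=1,\qquad \mathcal P_4=\tfrac12\mathcal S^2+O(|x|^6),
\]
for polynomials $\mathcal P_4$ and $\mathcal S=z+O(|x|^2)$.
Indeed the point belongs to $\Sigma^{4\mathrm{th}}_{n-1}$, and $\mathcal P_4$ is the ansatz of \cite[Section 3.1]{FZ}.
The frequency of $u-\mathcal P_4$ is not in $[4,5)$, by \cite[Propositions 4.12(b) and 4.15]{FRS} and \cite{FrSa}.
Frequency at least five gives the stated remainder, by the monotonicity formula of \cite[Section 4]{FZ} and \cite[Lemma 4.1(b)]{FRS}.

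\begin{remark}\label{rem:kim}
In \cite[Section 1.2]{Kim}, the anomalous stratum with $n=5$, $m=3$ is bounded by dimension one, using the inequality $|\nu_i|\le\nu$ for the eigenvalues of $A$, quoted from \cite{FRS}.
This is incompatible with the examples in \cite[Appendix]{FiS}, where the anomalous set has dimension $m-1$.
We use neither this inequality nor any result of \cite{Kim}.
The stratum in question is covered by Section~\ref{sec:anomalous}.
\end{remark}

\section{Comparison of neighboring singular points}\label{sec:compare}

In this section the piece $E$ is of one of two types.
\begin{enumerate}
\item[(L)] All its points have the same $m\le n-2$, and $\varrho$ controls $p$.
\item[(T)] All its points are as in (K3) and not as in (K4), so that $3<\lambda\le4$.
Inclusion \eqref{eq:slab} holds with fixed constants, and $\varrho$ controls $p$, $p_3$, and $\lambda$.
\end{enumerate}
We fix a base point $\xi=(0,0)$.
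For $\xi'=(x',t')\searrow\xi$ we write
\[
 d=|x'|,\qquad T=u^{t'}-u .
\]
The increment $T$ is nonnegative, subharmonic, and harmonic in $\Omega$.
Monotonicity gives $x'\in K$, hence $V_\xi\subset L$.

\subsection{Jacobi fields}
In case (L) put $\Lambda=L$.
In case (T), for a blow-up $q$ put $\Lambda=\{q=0\}\cap L$.
Along the corresponding radii the sets $K/r_j$ accumulate only on $\Lambda$.
In case (T) this is because $\mathcal P\ge-C|x|^5$ and $h(r)\gg r^5$.

A \emph{Jacobi field} is a function $J\in H^1_{\rm loc}$ that is harmonic outside $\Lambda$ and vanishes quasi-everywhere on $\Lambda$.
In case (L), and in case (T) with $\lambda=4$, the set $\Lambda$ is polar and Jacobi fields are simply harmonic functions.
We call these the \emph{polar cases}.

\begin{lemma}\label{lem:compact}
Let $q$ be a nonzero homogeneous Signorini solution of noninteger degree.
In a ball $B$, let $w_j^\pm$ be continuous superharmonic functions converging uniformly to $q$.
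Let $f_j\in H^1(B)$ be uniformly bounded, and harmonic near any given compact subset of $B\setminus\Lambda$ for large $j$.
Suppose that, for some $\eps_j\to0$, the functions $g_j^\pm=(\pm f_j-\eps_j)_+$ are subharmonic and vanish on the support of $\Delta w_j^\pm$.
Then a subsequence of $f_j$ converges in $L^2_{\rm loc}$, and locally uniformly outside $\Lambda$, to a Jacobi field $J$.
If $\sup|f_j|$ over a smaller ball stays away from zero, then $J\ne0$.
In the polar cases the same holds without the functions $w_j^\pm$.
\end{lemma}
\begin{proof}
Convergence outside $\Lambda$ follows from interior estimates.
By Caccioppoli's inequality $g_j^\pm\rightharpoonup J_\pm$ in $H^1_{\rm loc}$, and the submean inequality gives the assertion $J\ne0$.
This finishes the polar cases.

The measures $\Delta w_j^\pm$ have locally bounded mass, so $w_j^\pm\to q$ strongly in $H^1_{\rm loc}$.
For a cutoff $\eta$, the identity $\int\nabla w_j^\pm\cdot\nabla(\eta g_j^\pm)=0$ therefore passes to the limit.
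Hence $J$ vanishes on the relatively open set $O=\{y\in L:\partial_zq(y,0+)<0\}$.
The relative boundary of $\Lambda$ has locally finite $\HH^{n-2}$ measure, by Focardi and Spadaro \cite{FoS}.
In the relative interior of $\Lambda$ the function $\partial_zq(\cdot,0+)$ is analytic, and by unique continuation it vanishes identically on no component.
So $\Lambda\setminus O$ has $\sigma$-finite $\HH^{n-2}$ measure and is polar.
\end{proof}

Call $\kappa>0$ \emph{nonresonant} at $\xi$ if no blow-up at $\xi$ admits a nonzero Jacobi field with $|J|\le|x|^\kappa$ on $\R^n$.
By separation of variables, such a field would be homogeneous of degree $\kappa$.
In case (T) a nonresonant $\kappa$ differs from $\lambda$, since $q$ is itself a Jacobi field.

\begin{lemma}\label{lem:gap}
In the polar cases every noninteger is nonresonant.
If $\lambda\in(3,4)$ and $k\in\{1,3\}$, every $\kappa>k$ close enough to $k$ is nonresonant.
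If all blow-ups are multiples of $\psi$, every $\kappa\notin\frac12\mathbb Z$ is nonresonant.
\end{lemma}
\begin{proof}
The first assertion is clear.
For the third, derivatives along the edge $\{s=z=0\}$ preserve Jacobi fields and lower the degree by one.
So finitely many of them produce a nonzero homogeneous solution in the slit plane, whose degree lies in $\frac12\mathbb Z$.

Suppose that the second assertion fails along $\kappa_j\downarrow k$.
Jacobi fields of noninteger degree are even, because their odd part is entire.
Normalized $\lambda$-homogeneous Signorini solutions form a compact set.
So Lemma~\ref{lem:compact} yields such a solution $q$ with a nonzero even Jacobi field $J$ of degree $k$.
Since $q$ is not a polynomial on a half-space, both $\Lambda$ and $L\setminus\Lambda$ have nonempty interior in $L$.

On the upper hemisphere consider $\mathsf Q(f)=\int|\nabla f|^2-k(k+n-2)f^2$.
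Let $\mathcal O$ be spanned by the odd spherical harmonics of degree at most $k$, and $\mathcal N$ by the even ones of degree at most $k-1$.
Both have the dimension of the space of polynomials on $L$ of degree at most $k-1$.
We have $J\notin\mathcal O$, for otherwise $J$ has zero Cauchy data on $L\setminus\Lambda$.
Moreover $\mathsf Q(J)=0$, $J$ is $\mathsf Q$-orthogonal to $\mathcal O$, and $\mathsf Q\le0$ on $\mathcal O$.
Thus $\mathsf Q\le0$ on $\mathcal O\oplus\R J$, and this space contains some $f\ne0$ that is $L^2$-orthogonal to $\mathcal N$.
By the Neumann eigenfunction expansion, $f$ is an even spherical harmonic of degree $k$.
It vanishes on $\Lambda$, hence on $L$, hence everywhere.
This is a contradiction.
\end{proof}

\subsection{Two estimates at the base point}
Set $k=1$ and $\kappa_1=1/2$ in case (L).
In case (T) set $k=2$ and fix a nonresonant $\kappa_1\in(1,2)$.

\begin{lemma}\label{lem:decay}
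Let $r\le r_0$.
Let $f$ be Lipschitz in $B_r$ and harmonic in $\Omega\cap B_r$, with $f=O(|x|^k)$ at the origin and $|f|\le\eps(|x|/r)^k$ on $K\cap B_r$.
Then $\|f\|_{\rho r}\le C\rho^{\kappa_1}(\|f\|_r+\eps)$ for $\rho\le1$, where $C$ is independent of $f$, $r$, $\eps$.
\end{lemma}
\begin{proof}
Otherwise there are $f_j,r_j,\eps_j$ for which $N_j=\max_{\rho\le1}\rho^{-\kappa_1}\|f_j\|_{\rho r_j}$ is much larger than $\|f_j\|_{r_j}+\eps_j$.
The maximum is attained, since $k>\kappa_1$, at some $\rho_j\to0$.
The functions $\hat f_j=f_j(\rho_jr_j\,\cdot)/(N_j\rho_j^{\kappa_1})$ satisfy $\|\hat f_j\|_1=1$ and $\|\hat f_j\|_R\le R^{\kappa_1}$.
They tend to zero on the rescaled contact sets.
Apply Lemma~\ref{lem:compact}, with $w_j^\pm$ the normalized remainders of $u$ at scale $\rho_jr_j$.
The limit contradicts nonresonance.
\end{proof}

\begin{lemma}\label{lem:increment}
For small $t'\ge0$ and $r\le r_0$,
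\begin{equation}\label{eq:increment}
 \|T\|_{2r_0}\le Ct',\qquad T(r\omega)\ge c\,t'r^\mu .
\end{equation}
One may take $\mu=1$ at every point of $\Sigma^*$ with $m=n-1$, any $\mu>0$ in the polar cases, and any $\mu>1/2$ if all blow-ups are multiples of $\psi$.
\end{lemma}
\begin{proof}
The upper bound follows from $0\in I_0$ and subharmonicity.
By the maximum principle, each component of $\Omega$ reaches a point of $\partial B_1$ where $u>0$.
So \eqref{eq:increase} and Harnack's inequality give $T\ge ct'$ on compact subsets of $\Omega$, as in \cite[Lemma 9.2]{FRS}.
For $m=n-1$ we now apply \eqref{eq:slab} and Hopf's lemma.
For $\psi$, the set $\Omega$ contains a neighborhood of the vertex in each closed cone disjoint from the slit, except for the vertex itself.
We compare $T$ with the first Dirichlet harmonic of such a cone, whose degree tends to $1/2$ as the cone grows.

In the polar cases, let $T_j$ be positive and harmonic in $\Omega\cap B_{r_0}$, and let $r_j\to0$.
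Outside a closed polar set, $T_j(r_j\,\cdot)/T_j(r_j\omega)$ subconverges to a positive harmonic function.
This limit extends superharmonically to $\R^n$, so it is at least $c_0(n)>0$ in $B_{1/2}$.
Hence, for each $\rho<1/2$, we have $T(\rho r\omega)\ge\frac12c_0T(r\omega)$ once $r$ is small in terms of $\rho$.
Iterate with $\rho^\mu\le c_0/2$.
\end{proof}

\subsection{The parameter estimate}
Let $Y$ be a linear map of the form $\alpha\,\mathrm{Id}$ plus a skew map.
For $\Phi(x)=x'+e^Yx$ put $\Phi^*f=e^{-2\alpha}f\circ\Phi$; this preserves solutions of \eqref{eq:obstacle}.
The affine field $X(x)=b+Yx$ acts by $Xf=X\cdot\nabla f-2\alpha f$.
The function $Xu$ is Lipschitz, is harmonic in $\Omega$, and vanishes on $K$.

Let $\fm$ be a vector space of such maps $Y$.
Let $\fh$ be a vector space of harmonic polynomials with terms of degree two and three only.
Let $a\in(1,2]$ and $\mathcal R_r=\{|y|\le r,\ |z|\le r^a\}$.
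In case (T) we always take $a=2$, $\kappa>3$, and $\fh$ the space of harmonic cubic forms odd in $z$.

\begin{proposition}\label{prop:main}
Let $\kappa\in(1,4)$ be nonresonant, and let \eqref{eq:increment} hold with $\mu\le1$. Assume:
\begin{enumerate}
\item[(A1)] For $\xi'\searrow\xi$ there are $Y\in\fm$ and $H\in\fh$, tending to zero, such that
\[
 D:=\Phi^*u^{t'}-u-H=o(|x|^\kappa)\quad\text{as }x\to0 .
\]
\item[(A2)] Either $\fm$ and $\fh$ are both trivial, or the contact sets of $u$ and $\Phi^*u^{t'}$ in $B_{r_0}$ lie in a fixed set $\{|z|\le C|x|^a\}$ and each element of $\fh$ is $O(r^\kappa)$ on $\mathcal R_r$.
\item[(A3)] If $Y\in\fm$, $H\in\fh$, and $Yu-H=O(|x|^\kappa)$, then $Y=0$ and $H=0$.
\end{enumerate}
Then $E$ has order $\kappa+1-\mu$ at $\xi$, and $\|D\|_r\le Cd\,r^\kappa$ for $r\le r_0$ as $\xi'\searrow\xi$.
For each $e\in V_\xi$ there are $Y_e\in\fm$ and $H_e\in\fh$ with
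\begin{equation}\label{eq:tangent}
 \partial_eu+Y_eu-H_e=O(|x|^\kappa).
\end{equation}
If $\fm$ and $\fh$ are trivial, there is $M$ such that $\|x'\cdot\nabla u\|_r\le Md\,r^\kappa$ for $Md\le r\le r_0$.
\end{proposition}
\begin{proof}
Put $\theta=d+t'+|Y|+|H|$. By \eqref{eq:increment}, $\|D\|_{r_0}\le C\theta$.

\smallskip\noindent\emph{Step 1: $\|D\|_r\le C\theta r^\kappa$ for $r\le r_0$.}
If not, there is a sequence $\xi_j\searrow\xi$ with $N_j=\max_{r\le r_0}r^{-\kappa}\|D_j\|_r\gg\theta_j$.
By (A1) the maximum is attained, at some $r_j\to0$.
The functions $f_j=D_j(r_j\,\cdot)/(N_jr_j^\kappa)$ satisfy $\|f_j\|_1=1$ and $\|f_j\|_R\le R^\kappa$.

Let $u_j=\Phi_j^*u^{t_j}$.
By (A2), the rescaled $H_j$ is at most some $\eps_j\to0$ on the two rescaled contact sets in any fixed ball.
Where $f_j>\eps_j$, the rescaled $u_j$ is therefore positive and $\Delta f_j\ge0$.
So $(f_j-\eps_j)_+$ is subharmonic and vanishes on the contact set of the rescaled $u_j$.
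The same holds for $(-f_j-\eps_j)_+$ and $u$.
In case (L), both contact sets accumulate on $L$ by (K1), and Lemma~\ref{lem:compact} contradicts nonresonance.

In case (T), let $w_j,w$ be the remainders of $u_j,u$ from (K3).
Then $D_j=w_j-w+O(|H_j||x|^4)$, and the last term disappears in the rescaling.
Let $\Theta_j=\max\{h_j(r_j),h(r_j)\}$.
By (K3), $w_j(r_j\,\cdot)/\Theta_j$ and $w(r_j\,\cdot)/\Theta_j$ subconverge to $\lambda$-homogeneous functions $q'$ and $q$, not both zero.
If $q'\ne q$, then $f_j$ subconverges to a nonzero multiple of $q'-q$.
This cannot be bounded by $|x|^\kappa$, since $\kappa\ne\lambda$.
If $q'=q$, Lemma~\ref{lem:compact} applies with these two sequences as $w_j^\pm$, and again contradicts nonresonance.

\smallskip\noindent\emph{Step 2: $\theta\le Cd$.}
Suppose $d/\theta\to0$ along a sequence.
We may assume $(Y,H,t')/\theta\to(\bar Y,\bar H,\bar t)\ne0$.
We have
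\begin{equation}\label{eq:split}
 D=\Phi^*T+(\Phi^*u-u-H),
\end{equation}
and the bracket divided by $\theta$ converges uniformly to $\bar Yu-\bar H=O(|x|^2)$.
Step 1 and \eqref{eq:increment} give $c\,\bar t\,r^\mu\le C(r^\kappa+r^2)$ for all small $r$.
So $\bar t=0$ and $T/\theta\to0$.
Then $\bar Yu-\bar H=O(|x|^\kappa)$, contrary to (A3).

\smallskip\noindent\emph{Step 3: passage to the generator.}
Write $\Phi=e^X$ with $X(x)=b+Yx$ and $b=x'+O(d^2)$.
Let $\mathcal A=\int_0^1(e^{\vartheta X})^*\,d\vartheta$, so that $\mathcal AXu=\Phi^*u-u$.
If $\fh$ is trivial, put $\tilde H=0$.
Otherwise, $x'\in K$ gives $|b_z|\le Cd^a$.
On polynomials of degree at most three, with the norm $\sup_{\mathcal R_r}$ and $d\le r\le r_0$, the operator $X$ then has norm at most $Cd/r$; here we use $a\le2$.
So $\tilde H=\mathcal A^{-1}H$ is a well-defined harmonic polynomial, and for some $M_0$
\begin{equation}\label{eq:monomials}
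 \text{each monomial of $\tilde H$ is at most $Cd\,r^\kappa$ on $\mathcal R_r$},\qquad M_0d\le r\le r_0 .
\end{equation}
The function $G=Xu-\tilde H$ is harmonic in $\Omega$, equals $-\tilde H$ on $K$, and satisfies
\begin{equation}\label{eq:AG}
 \mathcal AG=D-\Phi^*T .
\end{equation}
We claim that, for some $M\ge4$ and all $\xi'$ close enough to $\xi$,
\begin{equation}\label{eq:G}
 \|G\|_r\le Md\,r^\kappa\qquad(Md\le r\le r_0).
\end{equation}

If not, there are $\xi_j\searrow\xi$ and $M_j\to\infty$ such that the maximum $N_j$ of $r^{-\kappa}\|G_j\|_r$ over $[M_jd_j,r_0]$ exceeds $M_jd_j$.
It is attained at some $r_j\to0$.
By \eqref{eq:monomials} and Lemma~\ref{lem:compact}, $f_j=G_j(r_j\,\cdot)/(N_jr_j^\kappa)$ subconverges to a Jacobi field $J\ne0$.
Since $d_j/r_j\to0$, the rescaled $\mathcal AG_j$ has the same limit outside $L$.
The rescaled $D_j$ tends to zero by Steps 1 and 2.
So \eqref{eq:AG} gives $J\le0$.

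We next examine $J$ at the origin, dropping the index $j$.
In case (L), the constant $\tilde H(0)$ disappears in the rescaling, by \eqref{eq:monomials}.
Lemma~\ref{lem:decay} applies to $G+\tilde H(0)$ with $\eps=Cd\,r^\kappa$.
It gives $J(0)=0$, contrary to the maximum principle.

In case (T), let $\tilde H_2$ consist of the terms of $\tilde H$ of degree at least two.
By \eqref{eq:monomials}, $\tilde H-\tilde H_2=cz+O(dr^\kappa)$ on $B_r$, with $|c|r^2\le Cdr^\kappa$.
Also $\nabla u=\nabla p+O(|x|^2)$ by (K3).
Hence, on $B_r$,
\[
 G=G_1+(b_z-c)\,\partial_zu+O(dr^\kappa),\qquad G_1=Xu-b_z\partial_zu-\tilde H_2=O(|x|^2).
\]
After rescaling this reads $f=g+\gamma\,r^{-1}(\partial_zu)(r\,\cdot)+o(1)$ on $B_1$, where $r^{-1}(\partial_zu)(r\,\cdot)\to z$.
Lemma~\ref{lem:decay} applies to $G_1$ and gives $\|g\|_\rho\le C\rho^{\kappa_1}(1+|\gamma|)$.
Since $\kappa_1>1$ and $|f|\le1$, one small fixed $\rho$ shows that $\gamma$ stays bounded.
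Therefore $J=\gamma z+O(|x|^{\kappa_1})$ for some real $\gamma$.
The sign of $J$ forces $\gamma=0$, and Hopf's lemma in each half-space gives $J=0$.
This proves \eqref{eq:G}.

\smallskip\noindent\emph{Step 4: conclusion.}
By \eqref{eq:AG} and \eqref{eq:G}, $\|\Phi^*T\|_{Md}\le Cd^{\kappa+1}$.
Since $d\omega\in\Phi(B_{Md})$, \eqref{eq:increment} yields $t'\le Cd^{\kappa+1-\mu}$.
In particular $T/d\to0$.
If $x'/d\to e$, divide \eqref{eq:split} by $d$ and pass to a subsequential limit to obtain \eqref{eq:tangent}.
Linearity extends it to $V_\xi$.
The last assertion is \eqref{eq:G}.
\end{proof}

Below, $\fm_0$ denotes the space of skew maps that send $L$ into $L^\perp$ and $L^\perp$ into $L$.
Every subspace of dimension $m$ close to $L$ equals $e^YL$ for a small $Y\in\fm_0$.
For $Y\in\fm_0$ the form $Yp$ is bilinear in $(y,z)$, and it vanishes only if $Y=0$.

\section{The lower strata}\label{sec:lower}

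\subsection{Ordinary points}
We use Campanato's iteration in the following form.
Let $\gamma>0$ be a noninteger, and suppose that on each small ball $B_r$ the function $f$ is within $Cr^\gamma$ of some harmonic function, in the $L^1$ mean.
Then the same holds with one harmonic polynomial of degree less than $\gamma$.

\begin{proposition}\label{prop:ordinary}
The ordinary points of $\Sigma^*$ form a negligible set.
\end{proposition}
\begin{proof}
Decompose them into pieces of type (L) on which $|u_\xi-p_\xi|\le C|x|^3$ uniformly.
The contact sets then lie in $\{|z|\le C|x|^{3/2}\}$.
Take $\fm=\fm_0$, $a=3/2$, $\kappa=5/2$, $\mu=1/4$, and let $\fh$ be the harmonic quadratic forms in $z$.
Aligning the kernels gives (A1), and (A2) is immediate.
Condition (A3) follows from the terms of degree two.
By Proposition~\ref{prop:main} the order is at least three, so Lemma~\ref{lem:projection}(i) covers the points with $\dim V_\xi\le n-3$.

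At the other points, $V_\xi=L$ has dimension $n-2$.
Interpolation with the $C^{1,1}$ bound gives $\nabla(u-p)=O(|x|^{3/2})$.
So \eqref{eq:tangent} says that, for $e\in L$,
\[
 \partial_eu=Q_e+O(|x|^{5/2}),\qquad Q_e=H_e-Y_ep ,
\]
where the quadratic form $Q_e$ vanishes on $L$.
Integrating along $L$, we get $u(y,z)\ge c|z|^2-C|z||x|^2-C|x|^{7/2}$.
Thus $|z|\le C|x|^{7/4}$ on $K$, and $|K\cap B_r|\le Cr^{n+3/2}$.
Since $\Delta(u-p)=-\one_K$, the function $u-p$ is within $Cr^{7/2}$ of its harmonic replacement on $B_r$, in the $L^1$ mean.
Campanato's iteration provides a harmonic cubic form $p_3$ with the same property.
We have $\partial_ep_3=Q_e$ for $e\in L$, so $p_3$ vanishes on $L$.
The function $u-p-p_3$ is harmonic in $\Omega$ and is $O(|x|^{7/2})$ on $K$.
The submean inequality now gives
\[
 u=p+p_3+O(|x|^{7/2}).
\]

Decompose these points into new pieces on which this estimate and the bound $|z|\le C|x|^{7/4}$ are uniform, and let $\varrho$ control $p_3$.
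Add to $\fh$ the harmonic cubic forms that vanish on $L$, and take $a=7/4$, $\kappa=13/4$, $\mu=1/8$.
Elements of $\fh$ are $O(r^{7/2})$ on $\mathcal R_r$, and (A1), (A3) hold as before.
The order exceeds four, and Lemma~\ref{lem:projection}(ii) applies.
\end{proof}

\subsection{Anomalous points}\label{sec:anomalous}
\begin{proposition}\label{prop:anomalous}
The anomalous points of $\Sigma^*$ form a negligible set.
\end{proposition}
\begin{proof}
Fix $m$ and regard these points as a piece of type (L).
Proposition~\ref{prop:main} applies with trivial $\fm$ and $\fh$, any $\kappa\in(1,2)$, and any small $\mu>0$.
Every order below three is attained, so the points with $\dim V_\xi\le n-4$ are negligible.
It suffices to prove order three when $V=V_\xi$ has dimension at least $n-3$.

By \eqref{eq:tangent} and \eqref{eq:growth}, each blow-up \eqref{eq:anomalous} is invariant along $V$.
Since $A\ne0$, we have $m=n-2$ and $\dim V=n-3$.
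In coordinates $(\bar y,s,z)\in V\times\R\times\R^2$, the only blow-up is $q=\nu(|z|^2-2s^2)$.

Write $A_1\preceq A_2$ if, for every $\eps>0$, $A_1\le C_\eps d^{-\eps}A_2$ as $\xi'\searrow\xi$.
With $D=u^{t'}(x'+\cdot)-u$, unit vectors $e\in V$, and $d^2\le r\le r_0$, we know that
\begin{equation}\label{eq:an-data}
 \|T\|_{r_0}\preceq d^3,\qquad \|D\|_r\preceq d\,r^2,\qquad\|\partial_eu\|_r\preceq r^2,\qquad r^2\preceq h(r).
\end{equation}
Split $x'=\bar x+\mathbf n$ with $\bar x\in V$ and $\mathbf n\perp V$.
Away from $L$,
\[
 (\nabla u)(r\,\cdot)=r\nabla p+r^{-1}h(r)(\nabla q+o(1)).
\]
This shows that $\|\mathbf n\cdot\nabla u\|_r\ge c|\mathbf n|h(r)/r$.
The last assertion of Proposition~\ref{prop:main}, at $r=Md$, then gives $|\mathbf n|\preceq d^2$.
Fix
\[
 e=\bar x/|\bar x|,\qquad \beta=1/200,\qquad \ell=d^{1+\beta},\qquad R=d^{19/20}.
\]
Let $\tilde u$ be either $u$ or $u^{t'}$.
Put $G=\partial_e\tilde u$ and $\bar u(\bar y,s,z)=u(0,s,z)$.
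By \eqref{eq:an-data}, Caccioppoli's inequality for $T$, and subharmonicity of $|G|$,
\[
 \|\tilde u-\bar u\|_{20R}\preceq R^3,\qquad\|G\|_{4R}\preceq R^2 .
\]
Choose a regular value $\theta\preceq R^3$ of $\bar u$ with $\theta>\|\tilde u-\bar u\|_{20R}$.
The set $\Omega_*=\{\bar u>\theta\}$ is smooth and invariant along $V$, and $\tilde u>0$ in $\Omega_*\cap B_{20R}$.

\smallskip\noindent\emph{Step 1: if $x_0\in\partial\Omega_*\cap\overline{B_{2R}}$ and $\rho=\dist(x_0,V)\ge R^{5/4}$, then $|G(x_0)|\preceq R^{9/4}$.}
Write $x_0=(\bar y_0,s_0,z_0)$.
Since $\bar u(x_0)=o(\rho^2)$, we have $|z_0|=o(\rho)$; by symmetry assume $s_0>0$.
On $B_{4\rho}$, the translate $\tilde u(\bar y_0+\cdot)$ differs from $u$ by $o(h(\rho))$, because $R^3\le\rho^{12/5}$.
Let $F=-\rho\,\partial_s\tilde u/h(\rho)$.
Rescaled by $\rho$ about $\bar y_0$, this function converges to $4\nu s$ outside $L$.
It is bounded in $L^2$, by Caccioppoli's inequality for $\tilde u(\bar y_0+\cdot)-p$.
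Its negative part is subharmonic.
Hence $F\ge-o(1)$ in $B=B_{\rho/2}(x_0)$, and $F\ge\nu$ in $B\cap\{|z|\ge\delta\rho\}$ for any fixed $\delta>0$.

We now use Caffarelli's barrier \cite{Caffarelli}. The function
\[
 F\pm\eta\,\frac{G}{\|G\|_{4R}}-\frac{c_0}{\rho^2}\Bigl(\tilde u-\frac{|x-x_0|^2}{2n}\Bigr)
\]
is harmonic in $B\cap\{\tilde u>0\}$ and nonnegative where $\tilde u=0$.
Fix $\delta$ so small that $\tilde u\le\rho^2/(16n)$ in $B\cap\{|z|\le\delta\rho\}$.
If $c_0$ and then $\eta$ are small constants, the function is also nonnegative on $\partial B$.
Evaluating at $x_0$ and using $|\nabla\tilde u|\le C\sqrt{\tilde u}$, we find
\[
 |G(x_0)|\le C\|G\|_{4R}\,\frac{\rho\,|\nabla\tilde u(x_0)|}{h(\rho)}\preceq R^2\rho^{-1}R^{3/2}\le R^{9/4}.
\]

\smallskip\noindent\emph{Step 2: smoothing along $V$.}
Let $J$ be the Perron solution of Laplace's equation in $\Omega_*\cap B_{2R}$, with data zero on $\partial\Omega_*$ and $G$ on the rest of the boundary.
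The derivatives $\partial_e^iJ$ vanish on $\partial\Omega_*\cap B_{2R}$, so their moduli extend subharmonically by zero.
Repeated use of Caccioppoli's inequality gives $|\partial_e^3J|\preceq R^{-1}$ in $\Omega_*\cap B_R$.
Since $V$ has codimension three, $1/\dist(\cdot,V)$ is harmonic outside $V$.
Step 1 and the maximum principle give
\[
 |G-J|\preceq R^{9/4}+R^{13/4}/\dist(\cdot,V).
\]
The segment $\{\ell\omega+\tau e:|\tau|\le d^{1-\beta}\}$ lies in $\Omega_*\cap B_R$, at distance $\ell$ from $V$.
Consequently both
\[
 \Gamma(\tau)=\partial_eu(\ell\omega+\tau e),\qquad\tilde\Gamma(\tau)=\partial_eu^{t'}(\ell\omega+\tau e)
\]
agree on this range with quadratic polynomials, up to an error
\[
 \preceq R^{9/4}+R^{13/4}/\ell+d^{3-3\beta}/R\le3d^{2+2\beta}.
\]

\smallskip\noindent\emph{Step 3: the parameter.}
By \eqref{eq:an-data}, $|\Gamma|\preceq\ell^2=d^{2+2\beta}$ for $|\tau|\le\ell$.
This bounds the constant and linear coefficients of its polynomial, so there is a number $c$ with
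\[
 |\Gamma(\tau)-c\tau^2|\preceq d^{2+\beta}\qquad(|\tau|\le d).
\]
Next, $\tilde\Gamma-\Gamma$ is the derivative of $T\preceq d^3$ along a segment of length $2d^{1-\beta}$.
As it is nearly a quadratic polynomial, $|\tilde\Gamma-\Gamma|\preceq d^{2+\beta}$.

Finally, $\ell\omega+\bar x=x'+x_*$ with $x_*=\ell\omega-\mathbf n$.
Both $u$ and $u+D$ are positive in $B_{\ell/4}(x_*)$, so $D$ is harmonic there.
Thus
\[
 |\tilde\Gamma(|\bar x|)|=|\partial_e(u+D)(x_*)|\preceq\ell^2+d\ell\preceq d^{2+\beta}.
\]
These three estimates give $|c|\preceq d^\beta$, and then $|\tilde\Gamma|\preceq d^{2+\beta}$ on $[0,|\bar x|]$.
It follows that
\[
 T(\ell\omega)\le\int_0^{|\bar x|}|\tilde\Gamma|+|D(x_*)|+|u(x_*)-u(\ell\omega)|
 \preceq d^{3+\beta}+d\ell^2+|\mathbf n|\ell\preceq d^{3+\beta}.
\]
By \eqref{eq:increment}, $t'\preceq d^{3+\beta}$, which is more than required.
\end{proof}

\section{The top stratum at odd frequencies}\label{sec:odd}

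From now on $m=n-1$.
For an analytic function $\varphi=O(|y|^2)$, let $U_\varphi$ be the Cauchy--Kovalevskaya solution of
\[
 \Delta U=1,\qquad U=|\nabla U|=0\quad\text{on }\{z=\varphi(y)\}.
\]
Then $U_\varphi=\frac12(z-\varphi)^2(1+O(|x|))$ and $U_0=p$.
For a form $P(y)$ of degree $k-1\ge2$, let $\hat P$ be the odd harmonic form with $\partial_z\hat P(y,0)=P$.
Comparing Cauchy data on the graph of $\varphi$ gives
\begin{equation}\label{eq:CK}
 U_{\varphi+P}=U_\varphi-\hat P+O(|x|^{k+1}).
\end{equation}
In the same way, $p+p_3=U_\varphi+O(|x|^4)$ in (K3) and $\mathcal P_4=U_\varphi+O(|x|^6)$ in (K4), for suitable polynomials $\varphi$.

We shall use the following observation twice. If $f\in C^{1,1}(B_2)$ and
\begin{equation}\label{eq:reflection}
 \int_{B_2\cap L}|f|+\int_{B_2}|z||\Delta f|\le\eps ,
\end{equation}
then on each half of $B_2$ the function $f$ is within $C\eps$ in $L^1$ of an odd harmonic function.
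To see this, subtract the half-space Poisson integral of the trace and the half-space Green potential of $\Delta f$.

\subsection{A power rate}
\begin{proposition}\label{prop:rate}
Let $w=u-U_\varphi=O(|x|^\lambda)$, and assume one of the following.
\begin{enumerate}
\item[(i)] $\lambda\in\{3,5\}$.
\item[(ii)] $\lambda=7/2$, \eqref{eq:growth} holds, $w(r\,\cdot)/h(r)$ converges locally uniformly to a positive multiple of $\psi$, and $\partial_ew=O(|x|^3)$ for all $e\in\{s=z=0\}$.
\end{enumerate}
Then $w=q+O(|x|^{\lambda+\beta})$ for some $\beta\in(0,1/2)$.
In case (i), $q=-\hat P_\pm$ on $\{\pm z>0\}$, for forms $P_+\ge P_-$ of degree $\lambda-1$.
In case (ii), $q=c\psi$ with $c>0$.
\end{proposition}
\begin{proof}
The function $w$ is superharmonic and nonnegative on the graph of $\varphi$.
A barrier on each side gives $w\ge-Cr^{\lambda-1}|z-\varphi|$ in $B_r$.
On $K$ we have $w=-U_\varphi$ and $\nabla w=-\nabla U_\varphi$.
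It follows that $|z-\varphi|\le C|x|^{\lambda-1}$ and $|w|+|x\cdot\nabla w|\le C|x|^{\lambda+1}$ on $K$.
Set
\[
 w_r=r^{-\lambda}w(r\,\cdot),\qquad Z_r=r\partial_rw_r=x\cdot\nabla w_r-\lambda w_r,\qquad\nu_r=-\Delta w_r\ge0 .
\]
On fixed balls, $w_r$ is bounded in $L^\infty\cap H^1$, the mass of $\nu_r$ is bounded, and $w_r\ge-Cr$ on $L$.
On $K/r$, outside which $w_r$ and $Z_r$ are harmonic, $|z|+|w_r|+|Z_r|\le Cr$.

Let $\mathcal B(f,g)=\int_{B_1}\nabla f\cdot\nabla g-\lambda\int_{\partial B_1}fg$, and let $W(r)=\mathcal B(w_r,w_r)$ be the Weiss energy.
Integration by parts gives
\begin{equation}\label{eq:parts}
 \mathcal B(w_r,g)=\int_{\partial B_1}Z_rg+\int_{B_1}g\,d\nu_r .
\end{equation}
Hence $rW'=2\mathcal B(w_r,Z_r)=2\int_{\partial B_1}Z_r^2+O(r)$.
Put $\zeta(r)=\|Z_r\|_2+r^{1/2}$.
Since $(|Z_r|-Cr)_+$ is subharmonic,
\begin{equation}\label{eq:zeta}
 \zeta(r)^2\le C\bigl(W(3r)-W(r)\bigr)+Cr .
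\end{equation}
As $W+Cr$ is bounded and nondecreasing, $\zeta\to0$.
By \eqref{eq:parts}, $W\to0$ as well, so $W\ge-Cr$.
Integration along rays gives
\begin{equation}\label{eq:homog}
 |w_r(\rho x)-\rho^\lambda w_r(x)|\le\zeta(r)\qquad(x\in B_2,\ \rho\le1).
\end{equation}

Let $\mathcal Q$ consist, in case (i), of the functions that equal an odd harmonic form of degree $\lambda$ on each half-space.
In case (ii) let $\mathcal Q=\{c\psi:c\ge0\}$.
We claim that for each small $r$ there is $Q\in\mathcal Q$ with
\begin{equation}\label{eq:near}
 \|w_r-Q\|_{L^1(B_1)}\le C\zeta(r).
\end{equation}

In case (i), $P=|y|^{\lambda-1}$ is a polynomial.
Green's identity for $w_r$ and $\hat P$ on the upper half-ball gives
\[
 \int_{B_1\cap L}Pw_r=-\int_{\partial B_1\cap\{z>0\}}\hat PZ_r+O(r)=O(\zeta).
\]
With $w_r\ge-Cr$ on $L$ and \eqref{eq:homog}, this shows that $w_r$ satisfies \eqref{eq:reflection} with $\eps=C\zeta$.
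The resulting odd harmonic functions $f$ obey $\|f(\cdot/2)-2^{-\lambda}f\|_{L^1(B_2)}\le C\zeta$, by \eqref{eq:homog}.
Expanding in homogeneous harmonics, each is within $C\zeta$ in $B_1$ of its part of degree $\lambda$.

In case (ii), let $c_r\psi$ be the $L^2(B_1)$ projection of $w_r$ on $\R\psi$, and let $\eps_r$ be the distance between them.
Then $c_r>0$ and $w_r/c_r\to\psi$.
Suppose $\eps_r/\zeta\to\infty$ along a sequence, and put $f=(w_r-c_r\psi)/\eps_r$.
By \eqref{eq:homog}, $f$ is bounded in $L^2(B_2)$.
We have $f\le Cr/\eps_r$ on $K/r$ and $f\ge-Cr/\eps_r$ on the slit.
So $(\pm f-Cr/\eps_r)_+$ are subharmonic, and Lemma~\ref{lem:compact} applies with $w_j^+=w_r/c_r$ and $w_j^-=\psi$.
The limit is a nonzero Jacobi field orthogonal to $\psi$.
It is $7/2$-homogeneous by \eqref{eq:homog}.
It depends only on $(s,z)$, since $\partial_ew_r=O(r^{1/2})$.
But such a field is a multiple of $\psi$.
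This proves \eqref{eq:near}.

Let $\mathcal E=w_r-Q$.
Since $\mathcal B(Q,Q)=0$, we have $W=2\mathcal B(w_r,\mathcal E)-\mathcal B(\mathcal E,\mathcal E)$.
Also $Q\ge-C|z|$, so $\int\mathcal E\,d\nu_r\le Cr$.
By \eqref{eq:parts},
\[
 W+\|\nabla\mathcal E\|_{L^2(B_1)}^2\le C\zeta^2+C\|\mathcal E\|_{L^2(\partial B_1)}^2 .
\]
By compactness of the trace, the last term is at most $\|\nabla\mathcal E\|_{L^2(B_1)}^2+C\|\mathcal E\|_{L^1(B_1)}^2$.
Hence $W\le C\zeta^2$.
With \eqref{eq:zeta}, this gives $W(r)\le\vartheta W(3r)+Cr$ for some $\vartheta<1$.
Therefore $|W|\le Cr^{2\beta}$ and $\zeta\le Cr^\beta$ for some $\beta\in(0,1/2)$.
Integrating $r\partial_rw_r=Z_r$, we obtain a limit $q$ with $\|w_r-q\|_1\le Cr^\beta$, and $q\in\mathcal Q$ by \eqref{eq:near}.
Superharmonicity of $q$ gives $P_+\ge P_-$ in case (i), and \eqref{eq:growth} gives $c>0$ in case (ii).
\end{proof}

\subsection{Two-sheeted expansions}
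For polynomials $\varphi_\pm=O(|y|^2)$ put
\[
 v=U_{\varphi_+}\one_{\{z>\varphi_+\}}+U_{\varphi_-}\one_{\{z<\varphi_-\}},\qquad g=\varphi_+-\varphi_- .
\]
We call the two graphs the \emph{sheets}, and $g$ the \emph{gap}.
The sheets form an \emph{expansion of order} $\gamma$ if $r^{-n}\int_{B_r}|u-v|\le Cr^\gamma$ for small $r$.
In Proposition~\ref{prop:rate}(i), formula \eqref{eq:CK} shows that $\varphi_\pm=\varphi+P_\pm$ give an expansion of order $\lambda+\beta$ with $g\ge0$.

We call the point \emph{cubic} if, for $\lambda=3$ and $\varphi=0$, the quadratic form $g_2=P_+-P_-$ is not zero.

\begin{lemma}\label{lem:bootstrap}
At a cubic point, suppose there is an expansion of order $\gamma\in[3+\beta,5]$ with $g\ge-C|y|^{\gamma-1}$.
If $0<\delta\le\beta/6$ and $\gamma+\delta\notin\mathbb N$, then there is an expansion of order $\gamma+\delta$.
Its sheets differ from the given ones by forms of degree at least $\gamma-1$.
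\end{lemma}
\begin{proof}
Let $f=u-v$, and let $O=\{\varphi_+<z<\varphi_-\}$ be the overlap. Then
\[
 \Delta f=\one_{\{u>0\}}-\one_{\{v>0\}}-\one_O,\qquad
 \Delta|f|\ge|\one_{\{u>0\}}-\one_{\{v>0\}}|-\one_O .
\]
In $B_r$ the overlap is a layer of thickness $O(r^{\gamma-1})$, so its Green potential is $O(r^\gamma)$.
Hence, on fixed balls, $f_r=r^{-\gamma}f(r\,\cdot)$ is bounded, $\Delta f_r$ has bounded total variation, and $f_r$ is bounded in $H^1$.
The support of $\Delta f_r$ lies in $\{|z|\le Cr\}$.

Let $w_r^+=r^{-3}(u-p)(r\,\cdot)$ and $w_r^-=r^{-3}(v-p)(r\,\cdot)$.
Both are uniformly within $Cr^\beta$ of $q$, and both have Laplacians of bounded total variation.
So $\|\nabla(w_r^\pm-q)\|_{L^2}\le Cr^{\beta/2}$ locally.
Now $f_+$ vanishes on $\{u=0\}$ and $f_-$ vanishes on $\{v=0\}$.
For a cutoff $\eta\ge0$ this gives $\int\nabla w_r^\pm\cdot\nabla(\eta(f_r)_\pm)\le0$.
Since $-\Delta q=g_2\,\HH^{n-1}|_L$, we conclude that
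\[
 \int_{B_2\cap L}|f_r|\,g_2\le Cr^{\beta/2}.
\]
The set $\{g_2\le r^{\beta/3}\}\cap B_2$ has measure at most $Cr^{\beta/6}$ in $L$.
Thus $f_r$ satisfies \eqref{eq:reflection} with $\eps=Cr^{\beta/6}$.

Apply Campanato's iteration to the odd reflection of $f$ from each half-space.
On each half of $B_r$, the function $f$ is within $Cr^{\gamma+\delta}$ of a fixed odd harmonic polynomial, in the $L^1$ mean.
As $f=O(|x|^\gamma)$, that polynomial is zero or is a form of degree $k\in[\gamma,\gamma+\delta)$.
Absorb it into the corresponding sheet by \eqref{eq:CK}.
The additional errors, including those in the slab $\{|z|\le C|x|^2\}$, are $O(|x|^{k+1})$.
\end{proof}

\subsection{The parameter estimate for two sheets}
Consider a piece whose points have expansions of order $\gamma\in(3,6]$, with uniformly bounded constants, degrees, and coefficients, on a fixed ball.
Let $\varrho$ control $p$.
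For $\xi'\searrow\xi$, write the sheets of $\xi'$ as analytic graphs $z=\varphi'_\pm(y)$ in the coordinates of the base point.
Put $g'=\varphi'_+-\varphi'_-$ and $x'=(y',z')$.
Here $d>0$: otherwise $T=O(|x|^2)$, and \eqref{eq:increment} would force $\xi'=\xi$.

\begin{lemma}\label{lem:sheets}
Each sequence $\xi'\searrow\xi$ has a subsequence with one of the following properties.
\begin{enumerate}
\item[(i)] $t'=O(d^{\gamma-1})$, and $(g-g')(d\,\cdot)=O(d^{\gamma-1})$ in $C^2(B_2)$.
\item[(ii)] There are numbers $\Theta\gg d^{\gamma-1}$ such that $t'\le C\Theta$ and $(g-g')(d\,\cdot)/\Theta$ converges in $C^2(B_2)$ to a positive constant.
\end{enumerate}
If moreover $g\ge-C|y|^{\gamma-1}$ uniformly on the piece, then the piece has order $\gamma-1$ at each point.
\end{lemma}
\begin{proof}
Let $F_\pm$ be the Cauchy--Kovalevskaya solution for $\varphi'_\pm$ minus the one for $\varphi_\pm$.
These functions are harmonic and uniformly bounded on a fixed ball.
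Put $\Theta=d^{\gamma-1}+d^{-1}(\|F_+\|_d+\|F_-\|_d)$.
By Taylor's formula with remainder $O(|x|^7)$, the functions $F_\pm(d\,\cdot)/(d\Theta)$ subconverge smoothly to harmonic polynomials $F_\pm^\infty$.

For $|y|\le Cd$ we have $\varphi_\pm-\varphi'_\pm=o(d)$, and on the graph of $\varphi_\pm$
\[
 \partial_zF_\pm=(1+o(1))(\varphi_\pm-\varphi'_\pm),\qquad F_\pm=O\bigl((\varphi_\pm-\varphi'_\pm)^2\bigr).
\]
So $F^\infty_\pm$ vanishes on $L$, and $(\varphi_\pm-\varphi'_\pm)(d\,\cdot)/\Theta\to\partial_zF^\infty_\pm(\cdot,0)$ locally uniformly.
The convergence also holds in $C^2$, because the left sides are polynomials of degree at most five up to $O(d^6/\Theta)$ in $C^2$.

On compact subsets of $\{\pm z>0\}$, the two expansions give $T(d\,\cdot)=F_\pm(d\,\cdot)+O(d^\gamma)$ in $L^1$.
By \eqref{eq:increment} with $\mu=1$ and Harnack's inequality, $t'\le C\Theta$.
If $\Theta=O(d^{\gamma-1})$, we are in case (i).
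Otherwise, along a subsequence, $F_\pm^\infty\ge0$ on $\{\pm z>0\}$, and the two polynomials are not both zero.
Liouville's theorem gives $F_\pm^\infty=\pm c_\pm z$, with $c_\pm\ge0$ and $c_++c_->0$.
This is case (ii).

Under the last hypothesis, $g(0)=0$ and $g'(0)\ge-Cd^{\gamma-1}$, which excludes (ii).
\end{proof}

\begin{proposition}\label{prop:odd}
The cubic points of $\Sigma^*$, and the points of $\Sigma^*$ described in (K4), form negligible sets.
\end{proposition}
\begin{proof}
At a point as in (K4), Proposition~\ref{prop:rate} gives an expansion of order $5+\beta$ with $g\ge0$.
On pieces where it is uniform, Lemma~\ref{lem:sheets} gives order $4+\beta$.
Lemma~\ref{lem:projection}(ii) applies.

At a cubic point, every expansion has $g=g_2+O(|y|^3)\ge-C|y|^3$.
So finitely many applications of Lemma~\ref{lem:bootstrap} produce an expansion of some order $\gamma>4$.
Decompose into pieces on which it is uniform and the rank of $g_2$ is constant.
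In case (ii) of Lemma~\ref{lem:sheets}, evaluation at $y=0$ gives $\Theta\le Cd^3$.
Hence, in both cases,
\[
 t'\le Cd^3,\qquad g(y')-g'(y')=O(d^3),\qquad\nabla^2g(y')-\nabla^2g'(y')=o(d).
\]
The points with $\dim V_\xi\le n-3$ are therefore negligible.

Since $g'(y')=0$, the second estimate shows that $V_\xi\subset\{g_2=0\}$.
So at the remaining points $g_2=cs^2$ has rank one, and $V_\xi=\{s=z=0\}$.
The sheets of $\xi'$ are tangent at $x'$, so $\nabla^2g'(y')$ also has rank one.
By the third estimate, its $ss$ entry tends to $2c>0$ and its other entries are $O(d)$.
Its restriction to $V_\xi$ is therefore $O(d^2)$.
Let $g_3$ be the cubic part of $g$.
If $x'/d\to e$, the third estimate now shows that $\nabla^2g_3(e)$ vanishes on $V_\xi\times V_\xi$.
These vectors $e$ span $V_\xi$, so $g_3=0$ on $V_\xi$. Consequently
\[
 g\ge cs^2-C|s||y|^2-C|y|^4\ge-C|y|^4 .
\]
This bound is preserved by further applications of Lemma~\ref{lem:bootstrap}, which lead to an expansion of order five.
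On smaller pieces where this expansion and the bound are uniform, Lemma~\ref{lem:sheets} gives order four.
Their tangent spaces have dimension at most $n-2$, so Lemma~\ref{lem:projection}(i) applies with $j=2$.
\end{proof}

\section{The top stratum at frequencies in \texorpdfstring{$(3,4]$}{(3,4]}}\label{sec:middle}

\begin{proposition}\label{prop:middle}
The points of $\Sigma^*$ that are as in (K3), but not as in (K4), form a negligible set.
\end{proposition}
\begin{proof}
Decompose them into pieces of type (T), and take $\fm=\fm_0$.
Let $\kappa\in(3,\lambda)$ be nonresonant at the base point; it exists by Lemma~\ref{lem:gap}.
Choose $Y$ to align the kernels, and let $H$ be the difference of the aligned cubic terms.
Then (A1) holds, because the frequency of $\xi'$ tends to $\lambda$.
Condition (A2) follows from \eqref{eq:slab}, since odd cubic forms are $O(r^4)$ on $\mathcal R_r$.
Condition (A3) follows from the terms of degrees two and three.

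If $\lambda=4$, we may take $\kappa=7/2$ and $\mu=1/4$.
The order exceeds four, and Lemma~\ref{lem:projection}(ii) applies.
If $\lambda<4$, we take $\mu=1$ and obtain order $\kappa>3$.
This covers the points with $\dim V_\xi\le n-3$.

Suppose now that $\lambda<4$ and $\dim V_\xi\ge n-2$.
Write $u=U_\varphi+w$ with $U_\varphi=p+p_3+O(|x|^4)$, so that $\nabla w=O(|x|^{\lambda-1})$.
For $e\in V_\xi$, formula \eqref{eq:tangent} gives
\[
 \partial_ew+\bigl[\partial_e(p+p_3)+Y_ep\bigr]=O(|x|^3).
\]
The bracket is a polynomial of degree at most two and is $O(|x|^{\lambda-1})$, so it vanishes.
Thus $\partial_ew=O(|x|^3)$.
By \eqref{eq:growth}, all blow-ups are invariant along $V_\xi$.
Hence $\lambda=7/2$ and $\dim V_\xi=n-2$.
There are only two possible normalized blow-ups, and $r\mapsto w(r\,\cdot)/h(r)$ is continuous, so only one occurs.
After choosing the direction of the $s$-axis, Proposition~\ref{prop:rate}(ii) gives
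\begin{equation}\label{eq:slit}
 u=p+p_3+c\,\psi+O(|x|^{7/2+\beta}),\qquad c>0 .
\end{equation}

Decompose these points into new pieces of type (T) with a common $\beta$.
Let $\varrho$ also control $c$ and the direction of the $s$-axis.
Let $\fm$ be spanned by $\fm_0$, the identity, and the infinitesimal rotations of $L$ that exchange the $s$-axis and the edge $\{s=z=0\}$.
A dilation by a factor $\Theta$ acts through $\Phi^*$ by fixing $p$ and multiplying $\psi$ by $\Theta^{3/2}$.
So, by the inverse function theorem, a small $Y\in\fm$ aligns the $z$-axes, the $s$-axes, and the coefficients $c$.
By \eqref{eq:slit}, (A1) then holds for a fixed $\kappa\in(7/2,7/2+\beta)$.
This exponent is nonresonant by Lemma~\ref{lem:gap}, and (A2) is unchanged.

To check (A3), suppose $Yu-H=O(|x|^\kappa)$, and blow up successively at degrees $2$, $3$, and $7/2$.
The first step gives $Yp=0$, so $Y$ has no component in $\fm_0$.
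The second gives $H=Yp_3$.
The third gives
\[
 0=Y\psi=\tfrac32\alpha\psi+(b\cdot y)\,\partial_s\psi ,
\]
where $\alpha$ is the dilation part of $Y$ and the edge vector $b$ determines its rotation part.
Hence $Y=0$ and $H=0$.

Proposition~\ref{prop:main} now gives order $\kappa+1-\mu$ for every $\mu\in(1/2,1]$.
This exceeds four when $\mu$ is close to $1/2$, and Lemma~\ref{lem:projection}(ii) applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:end}
A point of $\Sigma^*$ with $m\le n-2$ is ordinary or anomalous.
These points are covered by Propositions~\ref{prop:ordinary} and~\ref{prop:anomalous}.

At a point with $m=n-1$ we have $u=p+O(|x|^3)$ by (K2), so Proposition~\ref{prop:rate} applies with $\lambda=3$ and $\varphi=0$.
If $P_+\ne P_-$, the point is cubic.
If $P_+=P_-$, it satisfies the hypothesis of (K3).
Proposition~\ref{prop:odd} covers the cubic points and the points of (K4), and Proposition~\ref{prop:middle} covers the other points of (K3).

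Thus $\Sigma^*$ is negligible.
Every other point of $\Sigma$ has its parameter in $\pi_t(\Sigma^\infty)\cup(I\setminus I_0)$.
This set is Lebesgue null, and under the hypothesis of (c) it has dimension zero by \eqref{eq:FZ}.
Parts (b) and (c) follow.
Part (a) follows from (b) when $n=6$, and from $(n-2)/4<1$ when $n\le5$.\qed

\begin{thebibliography}{99}

\bibitem{Bates}
S. M. Bates, Toward a precise smoothness hypothesis in Sard's theorem,
\emph{Proc. Amer. Math. Soc.} \textbf{117} (1993), 279--283.

\bibitem{Caffarelli}
L. A. Caffarelli, The obstacle problem revisited,
\emph{J. Fourier Anal. Appl.} \textbf{4} (1998), 383--402.

\bibitem{CV}
M. Carducci and B. Velichkov, An epiperimetric inequality for odd frequencies in the thin obstacle problem,
\emph{J. Funct. Anal.} \textbf{289} (2025), 111115.

\bibitem{CMSW}
O. Chodosh, C. Mantoulidis, F. Schulze, and Z. Wang, Generic regularity for minimizing hypersurfaces in dimension 11,
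arXiv:2506.12852 (2025).

\bibitem{FRS}
A. Figalli, X. Ros-Oton, and J. Serra, Generic regularity of free boundaries for the obstacle problem,
\emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{132} (2020), 181--292.

\bibitem{FiS}
A. Figalli and J. Serra, On the fine structure of the free boundary for the classical obstacle problem,
\emph{Invent. Math.} \textbf{215} (2019), 311--366.

\bibitem{FoS}
M. Focardi and E. Spadaro, On the measure and the structure of the free boundary of the lower dimensional obstacle problem,
\emph{Arch. Ration. Mech. Anal.} \textbf{230} (2018), 125--184; correction, 783--784.

\bibitem{FrSa}
F. Franceschini and O. Savin, A note on the frequency gaps between integers in the thin obstacle problem,
arXiv:2412.13425 (2024).

\bibitem{FrSe}
F. Franceschini and J. Serra, Free boundary partial regularity in the thin obstacle problem,
\emph{Comm. Pure Appl. Math.} \textbf{77} (2024), 630--669.

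\bibitem{FZ}
F. Franceschini and W. Zato\'n, $C^\infty$ partial regularity of the singular set in the obstacle problem,
\emph{Anal. PDE} \textbf{18} (2025), 199--264; numbering as in arXiv:2102.00923.

\bibitem{Kim}
S. Kim, Generic regularity for the classical obstacle problem in dimension five,
arXiv:2611.39276 (2026).

\bibitem{Monneau}
R. Monneau, On the number of singularities for the obstacle problem in two dimensions,
\emph{J. Geom. Anal.} \textbf{13} (2003), 359--389.

\bibitem{SY}
O. Savin and H. Yu, Contact points with integer frequencies in the thin obstacle problem,
\emph{Comm. Pure Appl. Math.} \textbf{76} (2023), 4048--4074.

\bibitem{Schaeffer}
D. G. Schaeffer, An example of generic regularity for a nonlinear elliptic equation,
\emph{Arch. Ration. Mech. Anal.} \textbf{57} (1974), 134--141.

\bibitem{Simon}
L. Simon, Cylindrical tangent cones and the singular set of minimal submanifolds,
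\emph{J. Differential Geom.} \textbf{38} (1993), 585--652.

\end{thebibliography}
\end{document}
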